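\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{\mathscr F}
\def\J{\mathscr J}
\def\T{\mathscr T}
\def\V{\mathcal V}
\def\Ob{\overline{\mathcal O}}
\def\Sym{\mathfrak S}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\GL{\operatorname{GL}}
\def\Alt{\operatorname{Alt}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\ch{\operatorname{ch}}

\title{Support varieties of tilting and simple modules at small primes}
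\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G05, 20G10, 17B50, 20G42}

\begin{document}
\begin{abstract}
We compute the support variety of every indecomposable tilting module
of a general linear group in every positive characteristic, proving a
conjecture of Cooper. The proof inserts empty runners into an abacus so
as to pass from a small prime to a large one, where the theory of cells
applies. By a separate argument we also compute the support varieties of
all simple modules, in any type and any good characteristic, without
assuming Lusztig's character formula.
\end{abstract}

\maketitle

\section{Introduction}
We use \cite{Jantzen:book} as a general reference for representations
of algebraic groups. All modules for such groups are rational and
finite dimensional.

The table below concerns sixteen tilting modules for $\GL_4$, eight in
characteristic~$3$ and eight in characteristic~$5$. The support variety
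of each of them is the closure of a nilpotent orbit, and the last column
gives the Jordan type of this orbit.
$$\begin{array}{l|l|l}
p=3&p=5&\text{Jordan type}\\\hline
10,1   &18,3    &2,1^2\\
9,2    &17,4    &2,1^2\\
7,4    &13,8    &2,1^2\\
7,2^2  &13,4^2  &2,1^2\\
6,5    &12,9    &2^2\\
6,2^2,1&12,4^2,1&2,1^2\\
4^2,3  &8^2,5   &2,1^2\\
4^2,2,1&8^2,4,1 &2^2
\end{array}$$
These highest weights come from a paper of James and Mathas~\cite{JM}.
In each row the second weight is obtained from the first by inserting
two empty runners into an abacus, and James and Mathas show that this
operation preserves the decomposition numbers of $q$--Schur algebras
over~$\C$. It does not preserve modular decomposition numbers. For
instance, the numbers recorded in \cite[\S1]{JM} show that the Weyl
character of weight $(4^2,2,1)$ occurs twice in $T(6,5)$ when $p=3$,
while the corresponding multiplicity for $p=5$ is~$1$. Even so, the
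support varieties agree.

For $p=5$ the table follows from a theorem of Hardesty~\cite{Hardesty},
who proved Humphreys' conjecture~\cite{Humphreys} on the support
varieties of tilting modules for $\GL_n$ when $p>n$.
Cooper~\cite{Cooper} conjectured a formula for all $p$ and proved it in
several cases, including $p=2$. As far as we know, her conjecture has
remained open for $2<p\le n$. When $p<n$ the alcoves contain no weights,
and so the usual arguments with wall crossing functors are unavailable.

In this paper we prove Cooper's conjecture. We show that if a nilpotent
matrix lies outside the support variety of a tilting module then the
character of the module satisfies a vanishing condition which is
unaffected by empty runners. The theorem of James and Mathas turns this
character into the character of a quantum tilting module at a root of
unity of large order, and there the condition can be tested.

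We also settle the corresponding problem for the simple modules, where
the answer has previously depended upon Lusztig's character
formula~\cite{DNP}. This part of the paper does not use runner
insertion, and it applies to groups of every type.

\section{Abacuses and support varieties}
Let $K$ be an algebraically closed field of characteristic $p>0$, let
$G$ be a connected reductive group over $K$ and let $\g$ be its Lie
algebra. If $x\in\g$ and $x^{[p]}=0$ then every $G$--module $M$ becomes
a $K[X]/(X^p)$--module, with $X$ acting as~$x$. The {\sf support
variety} of a non--zero module $M$ is
$$\V(M)=\{\,x\in\g\mid x^{[p]}=0\text{ and $M$ is not free over }
             K[X]/(X^p)\,\}.$$
We need the following facts from~\cite{FP}. The set $\V(M)$ is closed
and $G$--stable. We have $\V(M\oplus N)=\V(M)\cup\V(N)$ and
$\V(M\otimes N)=\V(M)\cap\V(N)$, and the support variety of any term of
a short exact sequence lies in the union of the other two. Finally,
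$\dim\V(M)$ is the {\sf complexity} of $M$; that is, the rate of growth
of a minimal projective resolution of $M$ over the restricted enveloping
algebra~$u(\g)$.

For a dominant weight $\lambda$ let $\nabla(\lambda)$, $L(\lambda)$ and
$T(\lambda)$ be the induced, simple and indecomposable tilting modules
of highest weight~$\lambda$. Except in section~5 we take $G=\GL_n(K)$.
If $\tau$ is a partition of $n$ then $\tau'$ is its conjugate and
$\Ob(\tau)$ is the closure of the set of nilpotent matrices of Jordan
type~$\tau$.

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)\in\Z^n$ be a dominant
weight. The {\sf beads} of $\lambda$ are the integers
$\beta_i=\lambda_i+n-i$, for $1\le i\le n$. Given $e\ge2$, we display
them on an abacus with runners $0,1,\dots,e-1$ by placing the bead
$r+ea$ in row $a$ of runner~$r$. The {\sf $e$--content} of $\lambda$ is
$(n_0,\dots,n_{e-1})$, where $n_r$ is the number of beads on runner~$r$.
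Let $\kappa_e(\lambda)$ be the conjugate of the partition obtained by
sorting the $e$--content. Jantzen~\cite{Jantzen:Weyl} proved that, for
every $p$,
\begin{equation}\label{weyl}
\V(\nabla(\lambda))=\Ob(\kappa_p(\lambda)).
\end{equation}

An {\sf $e$--chain} is a set of beads any two of which differ by at
least~$e$. Define $\sigma_1,\sigma_2,\dots$ by requiring that
$\sigma_1+\dots+\sigma_j$ is the largest size of a union of $j$
$e$--chains. These numbers can be found by the familiar greedy colouring
of an interval graph. Take the beads in increasing order, and give the
bead $b$ the smallest {\sf colour} $j\ge1$ which has not been given to a
bead in the interval $[b-e+1,b-1]$.

\begin{Lemma}\label{greedy}
At most $e$ colours are used, the beads of colour $j$ form an $e$--chain
of size $\sigma_j$, and $\sigma_1\ge\sigma_2\ge\cdots$.
\end{Lemma}

\begin{proof}
By construction there are at most $e$ colours and each colour class is
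an $e$--chain. Fix $j$ and let $g_1<g_2<\cdots$ be the beads of colour
at most~$j$. The beads in $[b-e+1,b-1]$ have distinct colours, so a bead
$b$ is one of the $g_i$ if and only if fewer than $j$ of the $g_i$ lie
in this interval.

Let $b_1<b_2<\cdots$ be any union of $j$ $e$--chains; then
$b_i\ge b_{i-j}+e$ for $i>j$. We claim that $g_i$ exists and that
$g_i\le b_i$. Assume this for smaller indices. If the claim fails for
$i$ then the beads of colour at most $j$ which are less than $b_i$ are
exactly $g_1,\dots,g_{i-1}$. For $h\le i-j$ we have
$g_h\le b_h\le b_i-e$, so fewer than $j$ of these lie in
$[b_i-e+1,b_i-1]$. Thus $g_i=b_i$, a contradiction.

Hence the first $j$ colour classes contain $\sigma_1+\dots+\sigma_j$
beads. Exchanging class $j$ for class $j+1$ cannot increase this number,
so $\sigma_j\ge\sigma_{j+1}$.
\end{proof}

Write $\sigma_e(\lambda)=(\sigma_1,\sigma_2,\dots)$ and set
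$\tau_e(\lambda)=\sigma_e(\lambda)'$. By the Lemma, $\tau_e(\lambda)$ is
a partition of $n$ whose parts are at most~$e$.

Now fix $\ell\ge e$ and let $\lambda^+$ be the weight obtained by adding
$\ell-e$ empty runners on the right of the abacus. Thus the bead $r+ea$,
with $0\le r<e$, becomes $r+\ell a$. This map is strictly increasing and
it converts addition of $e$ into addition of~$\ell$. It therefore
matches the $e$--chains of $\lambda$ with the $\ell$--chains of
$\lambda^+$, and so
\begin{equation}\label{invariance}
\tau_\ell(\lambda^+)=\tau_e(\lambda)\quad\text{and}\quad
\kappa_\ell(\lambda^+)=\kappa_e(\lambda).
\end{equation}

\begin{Example}\label{example}
Let $n=6$, $e=5$, $\ell=7$ and $\lambda=(5,3^2,2^2,0)$. Here are the
abacuses of $\lambda$ and $\lambda^+=(9,5^2,2^2,0)$, with each bead
represented by its colour.
$$\begin{array}{*5c}\hline
1&\cdot&\cdot&2&3\\
\cdot&1&4&\cdot&\cdot\\
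2&\cdot&\cdot&\cdot&\cdot
\end{array}\qquad\qquad
\begin{array}{*7c}\hline
1&\cdot&\cdot&2&3&\cdot&\cdot\\
\cdot&1&4&\cdot&\cdot&\cdot&\cdot\\
2&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot
\end{array}$$
We find that $\sigma_5(\lambda)=(2^2,1^2)$, $\tau_5(\lambda)=(4,2)$ and
$\kappa_5(\lambda)=(5,1)$.
\end{Example}

Our main result is the following.

\begin{Theorem}\label{main}
Let $p$ be any prime and let $\lambda$ be a dominant weight of
$\GL_n(K)$. Then
$$\V(T(\lambda))=\Ob(\tau_p(\lambda)).$$
\end{Theorem}

This is Cooper's conjecture~\cite{Cooper}. It is usually phrased in
terms of subsystems whose positive roots $\alpha$ all satisfy
$\langle\lambda+\rho,\alpha^\vee\rangle\ge p$. Such a subsystem is the
same thing as a division of the beads into $p$--chains, and
$\sigma_p(\lambda)$ is the least upper bound of the types of these
divisions. The analogue of Theorem~\ref{main} for quantum groups at
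roots of unity of order greater than $n$ is due to
Ostrik~\cite{Ostrik:support}. For groups of other types, with $p$ larger
than the Coxeter number, see~\cite{AHR,AH}.

Our second result describes the simple modules.

\begin{Theorem}\label{simple}
Let $p$ be any prime and let $\lambda$ be a dominant weight of
$\GL_n(K)$. Then $\V(L(\lambda))=\Ob(\kappa_p(\lambda))$.
\end{Theorem}

This is a special case of Theorem~\ref{all types} below. Together
with~(\ref{invariance}), the two theorems account for the agreement
observed in the introduction.

\begin{Corollary}
Suppose that $p<\ell$ are primes. Then the Jordan types occurring in the
support variety of $T(\lambda)$ in characteristic $p$ are the same as
those for $T(\lambda^+)$ in characteristic~$\ell$. The same is true of
$L(\lambda)$ and $L(\lambda^+)$.
\end{Corollary}

We prove both inclusions in Theorem~\ref{main} by working with
characters, which we regard as elements of a Fock space.

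\section{The Fock space --- the upper bound}
Let $\F$ be the space of antisymmetric elements of
$\Q[t_1^{\pm1},\dots,t_n^{\pm1}]$ and let
$\Alt=\sum_{w\in\Sym_n}\operatorname{sgn}(w)w$. If $\lambda$ has beads
$\beta=(\beta_1,\dots,\beta_n)$ put $a_\lambda=\Alt(t^\beta)$; these
elements are a basis of~$\F$. The span of the $a_\lambda$ with
$\lambda_n\ge0$ is the truncated Fock space of~\cite{JM}, with $n$ beads
and with $v=1$.

For a $G$--module $M$ set $[M]=a_0\ch M\in\F$, so that
$[\nabla(\lambda)]=a_\lambda$ by Weyl's formula. Call
$\sum_i\beta_i^2$ the {\sf norm} of~$\lambda$. If $\mu<\lambda$ are
dominant then $\mu$ has the smaller norm. Hence $[T(\lambda)]$ is
$a_\lambda$ plus a combination of terms $a_\mu$ of smaller norm, and the
$[T(\lambda)]$ are also a basis of~$\F$.

Write $\F=\bigoplus_c\F_c$, where $\F_c$ is spanned by the $a_\lambda$
of $p$--content~$c$. By the linkage principle the $[T(\lambda)]$ of
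$p$--content $c$ are a basis of~$\F_c$.

Fix a matrix $x$ with $x^p=0$ and define
$$\T_x=\operatorname{span}_\Q\{\,[T(\mu)]\mid x\notin\V(T(\mu))\,\}.$$
Then $\T_x$ is stable under the projections $\F\to\F_c$. It is also
stable under multiplication by symmetric Laurent polynomials, because
these are spanned by tilting characters and tensor products of tilting
modules are tilting. Moreover, $T(\mu)$ is filtered by induced modules
with the same $p$--content as $\mu$. So (\ref{weyl}) shows that
\begin{equation}\label{block}
a_\mu\in\T_x\quad\text{whenever}\quad x\notin\Ob(\kappa_p(\mu)).
\end{equation}

We want to move the beads on different runners independently. For
$r\in\Z$ let $\epsilon_r$ be the projection of $\Q[t^{\pm1}]$ which
fixes $t^b$ if $b\equiv r\pmod p$ and kills it otherwise. Let $E$ be the
algebra of operators on $\Q[t^{\pm1}]$ spanned by the $t^k\epsilon_r$,
for $k,r\in\Z$. Then $E^{\otimes n}$ acts on
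$\Q[t_1^{\pm1},\dots,t_n^{\pm1}]$ and its $\Sym_n$--invariants
preserve~$\F$. The next Lemma rests on the well known action of the loop
algebra by translation functors; compare~\cite[\S7.5]{CR}.

\begin{Lemma}\label{stable}
The subspace $\T_x$ is stable under $(E^{\otimes n})^{\Sym_n}$.
\end{Lemma}

\begin{proof}
For $y\in E$ let $D(y)=y_1+\dots+y_n$, where $y_i$ is $y$ acting on the
variable~$t_i$. The elements $y$ for which $D(y)$ preserves $\T_x$ form
a Lie subalgebra $E'$ of~$E$. It contains every $t^k$, since $D(t^k)$ is
multiplication by a power sum.

Suppose that $p\nmid k$. The operator $D(t^k\epsilon_r)$ moves a bead
from runner $r$ to runner $r+k$, read modulo~$p$. So the summands of
$D(t^k)=\sum_{r=0}^{p-1}D(t^k\epsilon_r)$ map $\F_c$ into $p$ different
spaces $\F_{c'}$, and projecting shows that $t^k\epsilon_r\in E'$. If
$p\mid k$ then $E'$ contains
$$[t\epsilon_r,t^{k-1}\epsilon_{r+1}]=t^k\epsilon_{r+1}-t^k\epsilon_r$$
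for all $r$, as well as $t^k=\sum_{r=0}^{p-1}t^k\epsilon_r$; so again
$t^k\epsilon_r\in E'$. Thus $E'=E$.

Finally, $(E^{\otimes n})^{\Sym_n}$ is spanned by the elements
$y^{\otimes n}=y_1\cdots y_n$, and by Newton's identities these are
polynomials in $D(y),\dots,D(y^n)$.
\end{proof}

Let $\lambda$ have beads $\beta_1>\dots>\beta_n$, coloured as in
Lemma~\ref{greedy} with $e=p$. Let $d_i$ be the number of beads which
are smaller than $\beta_i$ and have the same colour, and put
$\gamma=\beta-pd$. Define
\begin{equation}\label{f}
f_\lambda=\Alt\Big(t^\gamma\prod(t_i^p-t_j^p)\Big),
\end{equation}
where the product is over the pairs $i<j$ for which $\beta_i$ and
$\beta_j$ have the same colour.

\begin{Lemma}\label{leading}
\begin{enumerate}
\item The element $f_\lambda$ is a positive multiple of $a_\lambda$ plus
a combination of terms $a_\mu$ of smaller norm.
\item If $x\notin\Ob(\tau_p(\lambda))$ then $f_\lambda\in\T_x$.
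\end{enumerate}
\end{Lemma}

\begin{proof}
Let $H\le\Sym_n$ be the group of permutations which preserve the
colouring. Expanding the Vandermonde determinants in (\ref{f}) gives
$$f_\lambda=\sum_{u\in H}\operatorname{sgn}(u)\Alt(t^{\gamma+p\,ud}).$$
On each colour class $d$ is strictly decreasing and, as the class is a
$p$--chain, $\gamma$ is weakly decreasing. By the rearrangement
inequality the scalar product $\gamma\cdot ud$ is at most
$\gamma\cdot d$, with equality only if $u\gamma=\gamma$. So if
$u\gamma\ne\gamma$ then the term indexed by $u$ is zero or has smaller
norm than~$\lambda$. If $u\gamma=\gamma$ then $\gamma+p\,ud=u\beta$ and
the term equals~$a_\lambda$. This proves~(i).

For (ii) put $\alpha_i=j-1+pd_i$, where $j$ is the colour of~$\beta_i$.
There are at most $p$ colours, so the $\alpha_i$ are distinct and
$\alpha_i\equiv\alpha_k\pmod p$ exactly when $\beta_i$ and $\beta_k$
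have the same colour. Hence $\Alt(t^\alpha)=\pm a_\mu$ for a weight
$\mu$ with $\kappa_p(\mu)=\tau_p(\lambda)$, and
$\Alt(t^\alpha)\in\T_x$ by~(\ref{block}). Let
$y=\bigotimes_{i=1}^n t^{\beta_i-\alpha_i}\epsilon_{\alpha_i}$. This
operator kills $t^{u\alpha}$ unless $u\in H$, in which case it sends it
to $t^{\gamma+p\,ud}$. Therefore
$$\sum_{w\in\Sym_n}wyw^{-1}\Alt(t^\alpha)
     =\Alt\big(y\Alt(t^\alpha)\big)=f_\lambda,$$
and $f_\lambda\in\T_x$ by Lemma~\ref{stable}.
\end{proof}

\begin{Proposition}\label{upper}
For every dominant weight $\lambda$ we have
$\V(T(\lambda))\subseteq\Ob(\tau_p(\lambda))$.
\end{Proposition}

\begin{proof}
Suppose that $x^p=0$ and $x\notin\Ob(\tau_p(\lambda))$. When $f_\lambda$
is written in the basis $\{[T(\mu)]\}$ the coefficient of $[T(\lambda)]$
is non--zero, by Lemma~\ref{leading}(i). By part (ii), $f_\lambda$ lies
in $\T_x$, which is spanned by a subset of this basis. So
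$[T(\lambda)]$ belongs to that subset; that is,
$x\notin\V(T(\lambda))$.
\end{proof}

\section{The main theorem}
It remains to show that $\V(T(\lambda))$ contains a matrix of Jordan
type $\tau_p(\lambda)$. This is where we insert runners.

Let $\tau=(\tau_1,\dots,\tau_m)$ be a partition of $n$ and divide
$\{1,\dots,n\}$ into consecutive intervals $I_1,\dots,I_m$ with
$|I_k|=\tau_k$. For $e\ge2$ let $\J_e(\tau)$ be the ideal of
$\Q[t_1^{\pm1},\dots,t_n^{\pm1}]$ generated by the differences
$t_i^e-t_j^e$ for which $i$ and $j$ lie in the same interval.

\begin{Lemma}\label{null}
Suppose that $x$ has Jordan type $\tau$, where $\tau_1\le p$, and that
$T$ is a tilting module with $x\notin\V(T)$. Then $[T]\in\J_p(\tau)$.
\end{Lemma}

\begin{proof}
First suppose that $\tau=(n)$. Say that a dominant weight is {\sf small}
if its beads satisfy $\beta_1-\beta_n<p$. A small weight $\nu$ lies in
the lowest alcove, so $T(\nu)=\nabla(\nu)$. The dimension of this module
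is $\prod_{i<j}(\beta_i-\beta_j)/(j-i)$, which is prime to $p$; hence
$x\in\V(T(\nu))$. If $\nu$ is not small then $\tau_p(\nu)\ne(n)$, so
$x\notin\V(T(\nu))$ by Proposition~\ref{upper}. Thus $\T_x$ has basis
$\{[T(\nu)]\mid\nu\text{ is not small}\}$. By Lemma~\ref{leading} the
elements $f_\nu$, for $\nu$ not small, lie in $\T_x$ and are triangular
with respect to this basis; so they span~$\T_x$. For these weights the
product in~(\ref{f}) is not empty. As $\J_p((n))$ is stable under
$\Sym_n$, we conclude that $\T_x\subseteq\J_p((n))$.

In general we may assume that $x=(x_1,\dots,x_m)$ lies in the Lie
algebra of the Levi subgroup $\prod_k\GL_{\tau_k}$, with each $x_k$ a
single Jordan block. The restriction of $T$ to this subgroup is
tilting~\cite{Donkin:tilting}, so it is a direct sum of modules
$T(\nu^1)\boxtimes\dots\boxtimes T(\nu^m)$. Since $x$ acts freely on
each summand, the tensor product property shows that in each summand
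some $x_k$ acts freely on~$T(\nu^k)$. By the first paragraph,
$$\ch T(\nu^k)\prod_{\substack{i,j\in I_k\\i<j}}(t_i-t_j)\in\J_p(\tau),$$
where the character is taken in the variables indexed by~$I_k$. The
product here divides~$a_0$, so $a_0\ch T\in\J_p(\tau)$.
\end{proof}

Fix an odd prime $\ell>\max(n,p)$, and let $\lambda\mapsto\lambda^+$ be
the insertion of $\ell-p$ empty runners into the $p$--abacus.
Following~\cite{JM}, let $\Theta\colon\F\to\F$ be the linear map with
$\Theta(a_\lambda)=a_{\lambda^+}$.

\begin{Lemma}\label{insert}
If $f\in\F\cap\J_p(\tau)$ then $\Theta(f)\in\J_\ell(\tau)$.
\end{Lemma}

\begin{proof}
There are unique Laurent polynomials $F_r(z_1,\dots,z_n)$, for
$r\in\{0,\dots,p-1\}^n$, such that
$f=\sum_rt^rF_r(t_1^p,\dots,t_n^p)$. By uniqueness, and since
$f\in\J_p(\tau)$, each $F_r$ lies in the ideal generated by the
$z_i-z_j$ with $i$ and $j$ in the same interval. Now observe that
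$\Theta(f)=\sum_rt^rF_r(t_1^\ell,\dots,t_n^\ell)$.
\end{proof}

For $e\ge2$ let $T_e(\lambda)$ be the indecomposable tilting module of
highest weight $\lambda$ for quantum $\GL_n$ over $\C$, where the
parameter of the associated $q$--Schur algebras is a primitive
$e^{\text{th}}$ root of unity~\cite{Donkin:book}. Tensor products of
these modules, and their restrictions to Levi subgroups, are again
tilting. As before we write $[Q]=a_0\ch Q$.

\begin{Lemma}\label{lift}
Suppose that $\lambda$ is a partition with at most $n$ parts. Then
$$\Theta[T(\lambda)]=[T_\ell(\lambda^+)]
          +\sum_{\mu<\lambda}c_\mu[T_\ell(\mu^+)]$$
for some integers $c_\mu\ge0$.
\end{Lemma}

\begin{proof}
In both the classical and the quantum case we have Donkin's formula
$(T(\lambda):\nabla(\mu))=[\nabla(\mu'):L(\lambda')]$, where the right
hand side is computed in rank at least $|\lambda|$;
see~\cite{Donkin:tilting} and~\cite[\S\S4.1, 4.2]{Donkin:book}. The
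decomposition matrix of the Schur algebra over $K$ is that of the
complex $q$--Schur algebra with $e=p$, multiplied on the right by a
unitriangular matrix of non--negative integers
\cite[Chapter~6]{Mathas}. Together these give
$[T(\lambda)]=[T_p(\lambda)]+\sum_{\mu<\lambda}c_\mu[T_p(\mu)]$ with
$c_\mu\ge0$.

By Donkin's formula and the theorem of Varagnolo and Vasserot~\cite{VV},
$[T_e(\mu)]=\sum_\nu b^e_{\nu\mu}(1)a_\nu$. Here $\nu$ runs over the
partitions with at most $n$ parts, and the $b^e_{\nu\mu}(v)$ are the
coefficients of the canonical basis of the level one Fock space for
$U_v(\widehat{\mathfrak{sl}}_e)$. James and Mathas
\cite[Theorem~4.5]{JM} prove that these polynomials are unchanged when
an empty runner is inserted. Applying this $\ell-p$ times gives
$b^p_{\nu\mu}(v)=b^\ell_{\nu^+\mu^+}(v)$. Every partition with at most
$n$ parts and the same $\ell$--content as $\mu^+$ is of the form
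$\nu^+$, so $\Theta[T_p(\mu)]=[T_\ell(\mu^+)]$. The Lemma follows.
\end{proof}

Since $\ell>n$ we can now use two known results about the
modules~$T_\ell(\lambda)$. Put $\zeta=\exp(\pi\sqrt{-1}/\ell)$.

\begin{Theorem}\label{known}
\begin{enumerate}
\item For $k\le n$, the character of every tilting module $T_\ell(\nu)$
for quantum $\GL_k$ takes a non--negative real value at
$(\zeta^{k-1},\zeta^{k-3},\dots,\zeta^{1-k})$.
\item If $\sigma_\ell(\lambda)=\sigma_\ell(\mu)$ then $T_\ell(\mu)$ is a
direct summand of $T_\ell(\lambda)\otimes Y$ for some tilting
module~$Y$.
\end{enumerate}
\end{Theorem}

Part (i) is due to Andersen~\cite{Andersen}. The value is zero if $\nu$
lies outside the lowest alcove; otherwise the character is a Weyl
character and the value is
$\prod_{i<j}\sin(\pi(\beta_i-\beta_j)/\ell)/\sin(\pi(j-i)/\ell)>0$.

Part (ii) is the type $A$ case of Ostrik's description of weight
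cells~\cite{Ostrik:ideals}, which rests on Soergel's character
formula~\cite{Soergel}. In detail, attach to $\lambda$ the dominant
alcove whose lower closure contains it; this alcove has coordinates
$k_{ij}=\lfloor(\beta_i-\beta_j)/\ell\rfloor$, for $i<j$. Two tilting
modules generate the same thick tensor ideal when their alcoves lie in
the same canonical right cell. By Lusztig and Xi~\cite{LX} this is the
same as lying in the same two--sided cell. By Lusztig and
Shi~\cite{Lusztig,Shi:book,Shi:order}, the two--sided cell of a dominant
alcove is determined by the largest sizes of unions of chains in the
poset $\{(i,j)\mid k_{ij}\ge1\}$; that is, by~$\sigma_\ell(\lambda)$.
See also~\cite{Hardesty}.

The use of quantum dimensions and Levi subgroups to detect support
varieties goes back to Ostrik~\cite{Ostrik:support}, and
Hardesty~\cite{Hardesty} also obtains his lower bound by comparison with
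the quantum group.

\begin{Proposition}\label{not null}
Let $Q$ be a direct sum of modules $T_\ell(\nu)$, one of which is
$T_\ell(\lambda)$, and let $\tau=\tau_\ell(\lambda)$. Then
$[Q]\notin\J_\ell(\tau)$.
\end{Proposition}

\begin{proof}
For $u\in(\C^\times)^m$ let $P(u)\in(\C^\times)^n$ be the point whose
coordinates indexed by $I_k$ are
$u_k\zeta^{\tau_k-1},u_k\zeta^{\tau_k-3},\dots,u_k\zeta^{1-\tau_k}$.
Write $\delta(M)$ for the value of $\ch M$ at $P(1,\dots,1)$. Then
$\delta$ is additive on direct sums and multiplicative on tensor
products. By restricting to the Levi subgroup $\prod_k\GL_{\tau_k}$ and
applying Theorem~\ref{known}(i), we see that $\delta(M)\ge0$ for every
tilting module~$M$.

Choose a dominant weight $\mu$ which is constant on each interval $I_k$
and which drops by $\ell$ from each interval to the next. The beads of
$\mu$ form $m$ runs of consecutive integers, of lengths
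$\tau_1,\dots,\tau_m$, and its $\ell$--chains are the sets containing at
most one bead from each run. The largest union of $j$ such chains has
$\sum_k\min(j,\tau_k)$ elements, so
$\sigma_\ell(\mu)=\tau'=\sigma_\ell(\lambda)$. The restriction of
$T_\ell(\mu)$ to the Levi subgroup has as a summand the indecomposable
tilting module of highest weight $\mu$, which is a product of powers of
determinants. Hence $\delta(T_\ell(\mu))\ge1$. Theorem~\ref{known}(ii)
now gives $\delta(T_\ell(\lambda))\delta(Y)\ge1$, and therefore
$\delta(Q)\ge\delta(T_\ell(\lambda))>0$.

Suppose that $a_0\ch Q\in\J_\ell(\tau)$. Every element of
$\J_\ell(\tau)$ vanishes at all of the points~$P(u)$. For generic $u$
the coordinates of $P(u)$ are distinct, because $\tau_k<\ell$, and so
$a_0(P(u))\ne0$. Thus $\ch Q$ vanishes at $P(u)$ for generic $u$, and
hence for all~$u$. This contradicts $\delta(Q)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
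Tensoring with a power of the determinant changes neither
$\V(T(\lambda))$ nor $\tau=\tau_p(\lambda)$, so we may assume that
$\lambda$ is a partition. Let $x$ have Jordan type $\tau$; then $x^p=0$
by Lemma~\ref{greedy}.

Suppose that $x\notin\V(T(\lambda))$. Then
$\Theta[T(\lambda)]\in\J_\ell(\tau)$, by Lemmas~\ref{null}
and~\ref{insert}. On the other hand, Lemma~\ref{lift} says that
$\Theta[T(\lambda)]=[Q]$ for a tilting module $Q$ which has
$T_\ell(\lambda^+)$ as a summand, and $\tau_\ell(\lambda^+)=\tau$
by~(\ref{invariance}). This contradicts Proposition~\ref{not null}.

So $x\in\V(T(\lambda))$. As $\V(T(\lambda))$ is closed and $G$--stable
it contains $\Ob(\tau)$, and Proposition~\ref{upper} gives the opposite
inclusion.
\end{proof}

\section{Simple modules}
The last section relied upon the positivity in Lemma~\ref{lift}. The
character of $L(\lambda)$ is not, in general, a positive combination of
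quantum simple characters, so for simple modules we argue differently.

In this section $G$ is either $\GL_n(K)$, with $p$ arbitrary, or a
simple simply connected group, not of type $A$, for which $p$ is good.
(The results for $\operatorname{SL}_n$ follow from those for $\GL_n$ by
restriction.) Let $\g=\n^-\oplus\h\oplus\n$ be a triangular
decomposition, with root system $\Phi$ and Weyl group~$W$. Fix a weight
$\rho$ which takes the value $1$ on every simple coroot, and set
$$\Phi_\lambda=\{\,\alpha\in\Phi\mid
        \langle\lambda+\rho,\alpha^\vee\rangle\in p\Z\,\}.$$
Since $p$ is good, $\Phi_\lambda$ is conjugate to the root system of a
standard Levi subgroup. Let $\mathfrak u_\lambda$ be the nilradical of
the corresponding parabolic subalgebra. Nakano, Parshall and
Vella~\cite[Theorem~6.2.1]{NPV} proved that
$\V(\nabla(\lambda))=G\cdot\mathfrak u_\lambda$. This is an irreducible
variety of dimension $|\Phi|-|\Phi_\lambda|$.

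\begin{Theorem}\label{all types}
For every dominant weight $\lambda$ we have
$\V(L(\lambda))=G\cdot\mathfrak u_\lambda$.
\end{Theorem}

Drupieski, Nakano and Parshall~\cite{DNP} proved this assuming that $p$
is at least the Coxeter number and that Lusztig's character formula
holds for all restricted weights. Our proof uses no character formula.
It detects support on hypersurfaces, an idea of Avramov and
Buchweitz~\cite{AB} which Negron and Pevtsova~\cite{NP} developed for
Hopf algebras. The additional step here is to let the equation of the
hypersurface involve the Harish-Chandra centre as well as the
$p$--centre.

We recall some facts from~\cite[\S\S2, 6, 9]{Jantzen:Lie}. Let $U$ be
the enveloping algebra of~$\g$. For $y\in\g$ the element
$\xi(y)=y^p-y^{[p]}$ is central in $U$, and the map $\xi$ is
$p$--semilinear and $G$--equivariant. Let $\xi_1,\dots,\xi_r$ be the
images of a basis of~$\g$. Then $U$ is free of finite rank over the
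polynomial ring $Z=K[\xi_1,\dots,\xi_r]$, and
$u(\g)=U/(\xi_1,\dots,\xi_r)$. If $f\in U$ has weight zero then there is
a unique $\bar f\in S(\h)=K[\h^*]$ with $f-\bar f\in\n^-U$, and $f$ acts
on a highest weight vector of weight $\lambda$ as $\bar f(\lambda)$. The
map $f\mapsto\bar f$ takes the central subalgebra $U^G$ isomorphically
onto the invariants for the dot action of~$W$. Finally, $\g$ has a
non--degenerate $G$--invariant bilinear form. We use the same symbol for
a weight and its differential, and $\mathfrak m_\eta$ denotes the
maximal ideal of $S(\h)$ at $\eta\in\h^*$.

Fix $\lambda$, put $L=L(\lambda)$ and $d=|\Phi|-|\Phi_\lambda|$, and
suppose for now that $d>0$.

\begin{Lemma}\label{critical}
There exist $y\in\h$ and $\omega\in U^G$ such that
\begin{enumerate}
\item the orbit $G\cdot y$ has dimension $d$;
\item $\omega L=0$; and,
\item if $f=\xi(y)+\omega$ then $0\ne\bar f\in\mathfrak m_\lambda^2$.
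\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\eta=\lambda+\rho\in\h^*$ and define $s\in\h$ by $(s,h)=\eta(h)$
for all $h\in\h$. Then $s$ is fixed by the stabilizer $W_\eta$
of~$\eta$. If $e_{\pm\alpha}$ are root vectors with
$[e_\alpha,e_{-\alpha}]=h_\alpha$ then
$\eta(h_\alpha)=\alpha(s)(e_\alpha,e_{-\alpha})$ and
$(e_\alpha,e_{-\alpha})\ne0$. So $\alpha(s)=0$ if and only if
$\alpha\in\Phi_\lambda$. Let $y\in\h$ satisfy $y^{[p]}=s$. Then
$\alpha(y)^p=\alpha(s)$ for all roots $\alpha$, which gives~(i).

Choose $g\in S(\h)$ with $g\equiv1$ modulo $\mathfrak m_\eta^2$ and
$g\in\mathfrak m_{\eta'}^2$ for all other $\eta'\in W\eta$. Replacing
$g$ by the product of its images under $W_\eta$, we may assume that $g$
is $W_\eta$--invariant. Then
$$\psi=\sum_{w\in W/W_\eta}w\big(g\,(s-\eta(s))\big)$$
is $W$--invariant and is congruent to $s-\eta(s)$ modulo
$\mathfrak m_\eta^2$. Take $\omega\in U^G$ with
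$\bar\omega(\nu)=\psi(\nu+\rho)$ for all $\nu\in\h^*$. Thus
$\bar\omega\equiv s-\lambda(s)$ modulo $\mathfrak m_\lambda^2$. Now
$\omega$ acts on $L$ as the scalar $\bar\omega(\lambda)=0$,
proving~(ii).

Next, $y^p-\lambda(s)=(y-\lambda(y))^p\in\mathfrak m_\lambda^2$, and
hence $\bar f=y^p-s+\bar\omega\in\mathfrak m_\lambda^2$. If
$\alpha\notin\Phi_\lambda$ then $\alpha(y)\ne0$ and $h_\alpha\ne0$, so
the reflection in $\alpha$ moves~$y$. Therefore $y^p-s$ is not invariant
under the dot action, whereas $\bar\omega$ is. So $\bar f\ne0$.
\end{proof}

\begin{Lemma}\label{infinite}
Let $f$ be as in Lemma~\ref{critical}. Then $L$ has infinite projective
dimension over $R=U/(f)$.
\end{Lemma}

\begin{proof}
Let $A=S(\h)/(\bar f)$. For any $R$--module $P$ the space $P/\n^-P$ is
an $A$--module. The element $f$ acts on
$U/\n^-U\cong S(\h)\otimes U(\n)$ as multiplication by $\bar f$, which
is injective. Since $U$ is free over $U(\n^-)$, the exact sequence
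$0\to U\xrightarrow{f}U\to R\to0$ shows that $H_i(\n^-,R)=0$ for $i>0$
and that $R/\n^-R\cong A\otimes U(\n)$.

Both $R$ and $L$ are graded by the weight lattice, with $\h$ in degree
zero. Suppose that $L$ has finite projective dimension. Then it has a
finite resolution $P_\bullet$ by graded summands of graded free
$R$--modules. By the last paragraph, each graded component of
$P_\bullet/\n^-P_\bullet$ is a finite complex of projective
$A$--modules, and the homology of $P_\bullet/\n^-P_\bullet$ is
$H_*(\n^-,L)$. The weight $\lambda$ occurs in $\bigwedge^i\n^-\otimes L$
only for $i=0$, and then only once. So the component of degree $\lambda$
is a finite projective resolution of $A/\mathfrak m_\lambda A$. By
Serre's criterion $A$ is regular at~$\lambda$. This is impossible,
because $0\ne\bar f\in\mathfrak m_\lambda^2$.
\end{proof}

\begin{Proposition}\label{complexity}
The variety $\V(L)$ has dimension at least $d$.
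\end{Proposition}

\begin{proof}
Put $\xi_0=\omega$, so that $\xi_0,\xi_1,\dots,\xi_r$ are central
elements of $U$ which kill~$L$. Let $N$ be the direct sum of the simple
$u(\g)$--modules, one from each isomorphism class, which are killed
by~$\omega$. Twisting by an element of $G$ does not change the
isomorphism class of $L$ or of~$N$.

Let $F$ be a finite resolution of $L$ by finitely generated free
$U$--modules; for example, the Chevalley--Eilenberg resolution. We use
the higher homotopies of Shamash and Eisenbud~\cite[\S7]{Eisenbud}.
These are $U$--linear maps $\theta_a\colon F\to F$ of degree $2|a|-1$,
for $a\in\N^{r+1}$, such that $\theta_0$ is the differential and
\begin{equation}\label{homotopy}
\Big(\sum_a\theta_a\chi^a\Big)^2=\sum_{i=0}^r\xi_i\chi_i
\end{equation}
for commuting indeterminates $\chi_0,\dots,\chi_r$. They exist by
induction on~$|a|$. Indeed, the coefficient of $\chi^a$
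in~(\ref{homotopy}) asks that a certain cycle of degree $2|a|-2$ in
$\End_U(F)$ be the boundary of~$\theta_a$. When $|a|=1$ this cycle is
some $\xi_i$, which is a boundary because it kills $L$; and $\End_U(F)$
has no homology in positive degrees.

Let $C=\Hom_U(F,N)$, a finite dimensional graded vector space, and let
$\partial(\chi)=\sum_a\theta_a^*\chi^a$, where $\theta_a^*$ is
composition with~$\theta_a$. This is a finite sum, and
$\partial(\chi)^2=0$ because the $\xi_i$ kill~$N$. Define
$$\Sigma=\{\,c\in K^{r+1}\mid
   \text{$\partial(c)\colon C\to C$ has non--zero homology}\,\}.$$
This is the locus where $\partial(c)$ has rank less than
$\frac12\dim C$, so it is closed.

Eisenbud's theorem~\cite[Theorem~7.2]{Eisenbud} says that a free
resolution $F$, with higher homotopies for a regular sequence, gives a
free resolution over the quotient ring. One reduces $F$ modulo the
sequence, tensors with the graded dual of the polynomial ring in the
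$\chi_i$, and uses the differential $\sum_a\theta_a\chi^a$. The theorem
is stated for commutative rings. It applies in the two cases below,
since all of the maps are $U$--linear and exactness can be checked over
a central polynomial subalgebra over which $U$ is free.

\begin{enumerate}
\item Take the sequence $\xi_1,\dots,\xi_r$ and the maps $\theta_a$ with
$a_0=0$. We find that $\Ext^*_{u(\g)}(L,N)$ is the cohomology of
$C\otimes K[\chi_1,\dots,\chi_r]$ with differential
$\partial(0,\chi_1,\dots,\chi_r)$, where each $\chi_i$ has degree~$2$.
\item Take a single non--zero element $f_c=\sum_ic_i\xi_i$, for
$c\in K^{r+1}$, and the maps $\sum_{|a|=j}c^a\theta_a$, for $j\ge0$.
(Passing to leading terms shows that $U$ is free over $K[f_c]$.) We find
that $\Ext^*_{U/(f_c)}(L,N)$ is the cohomology of $C\otimes K[X]$ with
differential $\partial(cX)$, where $X$ has degree~$2$. In large degrees
this complex is $2$--periodic, with differential $\partial(c)$ between
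the even and odd parts of~$C$. So $c\in\Sigma$ if and only if
$\Ext^i_{U/(f_c)}(L,N)\ne0$ for infinitely many~$i$.
\end{enumerate}

Let $f=\omega+\xi(y)$ and $R=U/(f)$. We claim that $\Ext^i_R(L,N)\ne0$
for all $i\ge0$. The ring $R$ is a finite module over $Z$, and $L$ is
killed by the maximal ideal $(\xi_1,\dots,\xi_r)$ of~$Z$. Completing at
this ideal changes neither the projective dimension of $L$ nor its Ext
groups with finitely generated modules. Over the completion $L$ has a
minimal projective resolution, and this is infinite by
Lemma~\ref{infinite}. So for each $i$ there is a simple $R$--module $S$,
killed by $\xi_1,\dots,\xi_r$, with $\Ext^i_R(L,S)\ne0$. As $f$ and
$\xi(y)$ kill $S$, so does $\omega$. Hence $S$ is a summand of $N$,
which proves the claim.

Twisting by $g\in G$ shows that the same claim holds with $f$ replaced
by $\omega+\xi(gy)$, or by any non--zero multiple of this element. Let
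$c(g)\in K^r$ be the vector of $p^{\text{th}}$ powers of the coordinates
of $gy$, so that $\xi(gy)=\sum_{i=1}^rc(g)_i\xi_i$. By~(ii), $\Sigma$
contains the closure of
$$\{\,(b,\,b\,c(g))\mid b\in K^\times\text{ and }g\in G\,\}.$$
By Lemma~\ref{critical}(i) this closure is irreducible of dimension
$d+1$, and it contains the origin. Consequently
$\Sigma_0=\{\,c\in K^r\mid(0,c)\in\Sigma\,\}$ has dimension at
least~$d$.

By (i), $\Ext^*_{u(\g)}(L,N)$ is a finitely generated graded module over
$K[\chi_1,\dots,\chi_r]$. Suppose that $c\in K^r$ is not in its support.
Localizing at $c$, we obtain an exact $2$--periodic complex of finitely
generated free modules over a regular local ring. Such a complex splits,
so it stays exact over the residue field, and $c\notin\Sigma_0$. Thus
the support of $\Ext^*_{u(\g)}(L,N)$ contains $\Sigma_0$, and the
dimensions of the groups $\Ext^i_{u(\g)}(L,N)$ have rate of growth at
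least~$d$. Therefore $L$ has complexity at least $d$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all types}]
If $L(\mu)$ is a composition factor of $\nabla(\lambda)/L(\lambda)$ then
$\mu<\lambda$ and, by the linkage principle, $\Phi_\mu$ is conjugate
to~$\Phi_\lambda$; so $\V(\nabla(\mu))=\V(\nabla(\lambda))$. By
induction on $\lambda$ it follows, as in~\cite{NPV}, that
$\V(L(\lambda))\subseteq G\cdot\mathfrak u_\lambda$. The variety on the
right is irreducible of dimension~$d$. If $d=0$ then both sides are
$\{0\}$, and if $d>0$ then they are equal by
Proposition~\ref{complexity}.
\end{proof}

Theorem~\ref{simple} now follows from Theorem~\ref{all types}
and~(\ref{weyl}).

\section{Examples}
We first return to the table in the introduction, where $n=4$ and $p=3$.
The weight $(6,5)$ has beads $0,1,7,9$ with colours $1,2,1,2$, so
$\tau_3(6,5)=(2^2)$. The weight $(4^2,3)$ has beads $0,4,6,7$ with
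colours $1,1,2,1$, so $\tau_3(4^2,3)=(2,1^2)$. The remaining rows are
similar. Every weight in the table has two beads on each of two runners,
so all sixteen simple modules have support variety~$\Ob(2^2)$.

Next take $n=6$, $p=5$ and $\lambda=(5,3^2,2^2,0)$, as in
Example~\ref{example}. Since $\dim\Ob(\tau)=n^2-\sum_j(\tau'_j)^2$, our
results give the following.
$$\begin{array}{c|c|c}
&\text{support variety}&\text{complexity}\\\hline
L(\lambda)&\Ob(5,1)&28\\
T(\lambda)&\Ob(4,2)&26
\end{array}$$
There is an elementary lower bound for $\V(T(\lambda))$. Cut the list of
beads into consecutive pieces, each of diameter less than $p$, and
restrict to the corresponding Levi subgroup. The summand containing the
highest weight has dimension prime to $p$, so the sizes of the pieces
give a Jordan type in $\V(T(\lambda))$. Here the beads are
$10,7,6,4,3,0$, and the largest types obtained in this way are $(3^2)$
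and $(4,1^2)$. The type $(4,2)$ does not arise from any such cut; the
argument of section~4 finds it after inserting two empty runners.

\end{document}
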